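\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
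\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[The critical dimension for centralizer rigidity]{The critical dimension for centralizer rigidity of twisted Weyl chamber flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the largest possible dimension of the centralizer of a non-affine $C^1$-small perturbation of an element of a Weyl chamber flow or twisted Weyl chamber flow. Above this dimension the perturbation is smoothly conjugate to a translation. No genericity is assumed, and there is no condition on the ranks of the simple factors, on the cocompact lattice, or on zero weights. The result holds for every accessible semisimple translation of a compact homogeneous space. For these maps it proves the isomorphic-centralizer conjecture of Damjanovi\'c, Wilkinson, Wu and Xu.
\end{abstract}

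\maketitle
\tableofcontents

\section{Introduction}

The smooth centralizer $\cZ(f)$ of a diffeomorphism $f$ is the group of $C^\infty$ diffeomorphisms commuting with $f$. Affine maps of homogeneous spaces tend to have large centralizers. Local centralizer rigidity asks how much of this symmetry can survive a perturbation that is not affine in any smooth coordinates.

Damjanovi\'c, Wilkinson, Wu and Xu \cite{DWWX} made three conjectures about a $C^1$-small perturbation $f$ of an affine $K$-system $f_0$. The first is that $\cZ(f)$ is a Lie group. The other two assume that $\cZ(f_0)$ has no rank-one factor. They predict that $f$ is smoothly conjugate to an affine map if $\cZ(f)$ has no rank-one factor either (Conjecture 2), or if $\cZ(f)$ is virtually isomorphic to $\cZ(f_0)$ (Conjecture 3).

Wang \cite{W26} studied twisted Weyl chamber flows of split groups whose simple factors have rank at least two. For generic $f_0$ she deduced rigidity from a lower bound on $\dim\cZ(f)$. For non-generic $f_0$ she deduced it from virtual isomorphism, under two further conditions. The center of $\cZ(f_0)$ must have dimension at least two in every simple factor, and the twisting representation must not have both a zero weight and an invariant skew form. She asked whether these conditions can be dropped, whether a dimension bound always suffices, and what the best bound is. We answer these three questions.

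\subsection{Setting and main results}

Let $G$ be a non-trivial connected Lie group, $\Gamma$ a cocompact lattice, $X=G/\Gamma$, and $f_0=L_{a_0}$ a left translation. Write $\g=\bigoplus_{s\in\R}\g(s)$, where $\g(s)$ collects the eigenvalues of $\Ad(a_0)$ of modulus $e^s$, and put
\[
\fu^-=\bigoplus_{s<0}\g(s),\qquad \fc=\g(0),\qquad \fu^+=\bigoplus_{s>0}\g(s).
\]
Throughout the paper we assume that \emph{$\Ad(a_0)$ is diagonalizable over $\mathbb C$, and $\fu^+$ and $\fu^-$ generate $\g$}. The second condition says that $f_0$ is accessible.

The main examples are the non-trivial elements of twisted Weyl chamber flows. There $G=G_0\ltimes_\rho\R^N$ and $\Gamma=\Gamma_0\ltimes\Z^N$, where $G_0$ is semisimple without compact factors and $\rho$ has no trivial summand. The element $a_0$ lies in a connected split Cartan subgroup $A$ of $G_0$ and is non-trivial in each simple factor. The case $N=0$ is the Weyl chamber flow.

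The adjoint group of $G/\mathrm{rad}\,G$ is a product of groups $S_j$, in each of which $\Gamma$ projects to an irreducible lattice $\Gamma_j$. The centralizer of $a_0$ in $S_j$ is reductive. Let $m_j\ge1$ be the codimension of a maximal compact subgroup in it.

By $\dim\cZ(f)$ we mean the dimension of the Lie algebra $\fz(f)$ of smooth $f$-invariant vector fields. This is the usual dimension whenever $\cZ(f)$ is a Lie group acting smoothly, as in \cite{W23,W26}. Define
\[
r(f_0)=\dim\cZ(f_0)-\min_j m_j+1.
\]

\begin{thm}\label{main}
Let $f_0$ be as above.
\begin{enumerate}
\item If $f\in\mathrm{Diff}^\infty(X)$ is sufficiently $C^1$-close to $f_0$ and $\dim\cZ(f)>r(f_0)$, then $f$ is $C^\infty$ conjugate to a translation $L_{a_1}$, with $a_1\in a_0\exp\fc$ close to $a_0$.
\item The map $f_0$ is a $C^\infty$ limit of diffeomorphisms $f$ that have $\dim\cZ(f)=r(f_0)$ and are not $C^1$ conjugate to any affine map.
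\end{enumerate}
\end{thm}

For a twisted Weyl chamber flow with $\Gamma_0$ irreducible, the formula reads
\[
r(f_0)=1+\dim M+\dim\ker(\rho(a_0)-1),
\]
where $M$ is a maximal compact subgroup of the centralizer of $a_0$ in $G_0$. For $a_0=\mathrm{diag}(e,\dots,e,e^{1-n})\in\mathrm{SL}_n(\R)$ and $N=0$ it gives $1+\dim\mathrm{SO}(n-1)$. So the example in \cite[Section 1.2]{W26} is extremal.

If $G_0$ is split and $f_0$ is generic, then $m_j$ is the rank of $S_j$, and we recover \cite[Theorem 1.1]{W26}. For an irreducible lattice the critical dimension is then $1$, however many simple factors there are. This answers a question in \cite{W23}.

\begin{cor}\label{conj3}
Suppose that $m_j\ge2$ for all $j$. If $f$ is sufficiently $C^1$-close to $f_0$ and $\dim\cZ(f)\ge\dim\cZ(f_0)$, then $f$ is $C^\infty$ conjugate to a translation. In particular this holds if the two centralizers are virtually isomorphic Lie groups.
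\end{cor}

For twisted Weyl chamber flows, $m_j\ge2$ just means that $S_j$ has real rank at least two. In general $\cZ(f_0)$ consists of affine maps \cite[Theorem A]{DWWX}. If $m_j=1$, then up to finite index it acts on $S_j/\Gamma_j$ through a compact extension of a flow, which is a rank-one factor. Thus Corollary \ref{conj3} proves Conjecture 3 for all our maps $f_0$.

\begin{rmk}
Suppose that $a_0\in A$, that $G_0$ is split, and that $\rho(a_0)$ fixes no non-zero vector. In Corollary \ref{conj3}, $a_1$ then centralizes $\fc$ by \eqref{zf0} below, so $a_1\in A$. With zero weights this can fail. Take $G=\mathrm{SL}_3(\R)\ltimes_{\Ad}\mathfrak{sl}_3(\R)$, a regular $a_0\in A$, and a small non-zero diagonal matrix $v$ in the second factor. The centralizers of $L_{a_0}$ and $L_{a_0v}$ are both virtually $\R^4$, but $\Ad(a_0v)$ has Jordan blocks. In such cases the conclusion of \cite[Theorem 1.2]{W26} must also be read as conjugacy to a translation.
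\end{rmk}

The first part of Theorem \ref{main} comes from a rigidity theorem for pairs in which the second map is only $C^0$-close to its model. Let $b\in G$ commute with $a_0$. Write $\g=\bigoplus\g_\chi$, where $\chi\in(\R^2)^*$ and the eigenvalues of $\Ad(a_0^{n_1}b^{n_2})$ on $\g_\chi$ have modulus $e^{\chi(n_1,n_2)}$. Let $\fs_j$ be the Lie algebra of $S_j$. We say that $(a_0,b)$ has \emph{higher rank} if, for every $j$, those $\chi$ for which $\g_\chi$ has non-zero image in $\fs_j$ span $(\R^2)^*$.

\begin{thm}\label{pair}
Let $(a_0,b)$ have higher rank. Let $f,g\in\mathrm{Diff}^\infty(X)$ commute, with $f$ sufficiently $C^1$-close to $f_0$ and $g$ sufficiently $C^0$-close to $L_b$. Then a single $C^\infty$ diffeomorphism conjugates $f$ and $g$ to translations by elements of $a_0\exp\fc$ and $b\exp\fc$ close to $a_0$ and $b$.
\end{thm}

\subsection{Some history and further questions}

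Centralizer rigidity for partially hyperbolic maps was introduced in \cite{DWX}. Generic elements of Weyl chamber flows were treated in \cite{W23}. Besides \cite{W26}, the closest work is that of Wang and Wilkinson \cite{WW}. They prove Conjecture 3 for diagonal maps of compact quotients of $\mathrm{SL}_n(\R)$, $n\ge5$, assuming that $f$ preserves volume and that its centralizer satisfies a quantitative regularity condition. Both \cite{W23} and \cite{WW} also assume a $C^2$ bound on $f$. Corollary \ref{conj3} needs none of these assumptions and covers $n=3,4$.

All three papers finish with the geometric method for local rigidity \cite{DK,VW}, which rests on presentations of $G$ by stable cycles. We use neither that method nor the results of those papers. From them we do take the idea of comparing symmetries with translations by means of holonomies and accessibility.

We borrow several other ideas. Our polynomial sections are a linear version of non-stationary normal forms \cite{GK}. Obtaining smoothness from invariance under a wall goes back to Margulis' proof of superrigidity \cite{Mar} and to Katok and Spatzier \cite{KS97}. Holonomies of nearly conformal cocycles are used as in \cite{KaSa}. The passage from smooth invariant bundles to a homogeneous structure is in the spirit of \cite{BFL}. The last step adapts Thurston's stability argument \cite{Th}.

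We do not prove Conjecture 2. Theorem \ref{pair} says nothing about a map whose extra symmetries are all of unipotent type, or all far from a given compact set of translations. We also leave aside translations that are not accessible or not semisimple.

\subsection{Organization and outline of the proof}

Section \ref{s:prelim} collects standard facts. In Section \ref{s:bundle} we unfold the center leaves of $f$ into a bundle on which $\exp\fu^\pm$ act. In Section \ref{s:dyn} we show that the dimension of the centralizer cannot drop in the limit $f\to f_0$. This reduces Theorem \ref{main}(1) to Theorem \ref{pair}. The examples for Theorem \ref{main}(2) are also given there.

Section \ref{s:smooth} is the core of the paper. We attach a finite-dimensional space of functions to each unstable leaf and show that its restrictions to Lyapunov directions are translation invariant. It follows that the invariant bundles of $f$ are smooth along the stable and unstable leaves. The argument needs no bound on the center exponents of $g$. In Section \ref{s:rigid} these bundles generate a central extension of $\g$, and integrating it gives the conjugacy.

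\section{Setting and preliminaries}\label{s:prelim}

\subsection{The group and the lattice}

Let $C$ be the group of all $c\in G$ such that $\Ad(c)$ preserves every $\g(s)$. It has Lie algebra $\fc$, contains the centralizer of $a_0$, and normalizes the simply connected nilpotent groups $U^\pm=\exp\fu^\pm$. Fix an inner product for which the $\g(s)$ are orthogonal and $e^{-s}\Ad(a_0)$ is an isometry of $\g(s)$. Give $X$ the associated right-invariant metric. We write $|u|=|\log u|$ for $u\in U^\pm$, and $|c|$ for the distance from $c$ to $e$ in $C$.

The spaces $\fu^\pm$ map to zero in every abelian or compact quotient of $\g$. Hence $\g$ is perfect, its radical $\fr=[\g,\fr]$ is nilpotent, and $\g/\fr$ has no compact factor. An ideal that maps onto $\g/\fr$ equals $\g$. Also $\Ad(G)$ is the identity component of an algebraic group. So there is $a\in\fc$, fixed by $\Ad(a_0)$, with $\ad a=s$ on $\g(s)$.

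Let $a_1\in C$ be close to $a_0$. An $L_{a_1}$-invariant vector field is a smooth map $Z:X\to\g$ with $Z(a_1x)=\Ad(a_1)Z(x)$. Being bounded, it takes values in $\fc$. Being Lipschitz, it is then constant along the orbits of $U^\pm$. Thus
\begin{equation}\label{zf0}
\fz(L_{a_1})=\ker(\Ad a_1-1).
\end{equation}

We use three classical facts about lattices.
\begin{enumerate}[(L1)]
\item $\Gamma$ meets the radical in a lattice and projects to a subgroup of finite index in $\prod\Gamma_j$. Each $\Gamma_j$ consists of semisimple elements and projects injectively to every simple factor of $S_j$ \cite{Rag,Geng}.
\item In a finite-dimensional representation of $G$, every $\Gamma$-invariant subspace is $G$-invariant \cite{Fur}. In particular $\Ad\Gamma$ and $\Ad G$ have the same linear span.
\item If $S_j$ has real rank at least two, then $\Gamma_j$ is arithmetic, and its subgroups of finite index have finite abelianization \cite{Mar}.
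\end{enumerate}

\begin{lem}\label{liouville}
Let $\fs'$ be a simple ideal of $\fs_j$, where $S_j$ has real rank at least two. There is $K_0$ such that $\|\Ad\gamma|_{\fs'}-1\|\ge(2\|\Ad\gamma\|)^{-K_0}$ for all $\gamma\in\Gamma_j\setminus\{e\}$.
\end{lem}

\begin{proof}
We may assume that $\Ad\gamma|_{\fs'}$ is close to $1$. By arithmeticity, a fixed power of $\gamma$ acts by an integer matrix $P$ on the sum of $\fs_j$ and a compact Lie algebra. By (L1), $P$ has an eigenvalue $\lambda\ne1$ on $\fs'$. The product of the non-zero eigenvalues of $P-1$ is a non-zero integer. This bounds $|\lambda-1|$ from below by a negative power of $2\|P\|$.
\end{proof}

Let $\tilde\g$ be the universal central extension of $\g$, with kernel $\tilde\fk$. It is finite-dimensional and perfect, and every perfect central extension of $\g$ is a quotient of it. Let $\tilde G$ be its simply connected group. The kernel of $\tilde G\to G$ is central, and $U^\pm$ lift to subgroups that generate $\tilde G$. Let $\tilde C$ and $\tilde\Gamma$ be the preimages of $C$ and $\Gamma$. The group $\tilde\Gamma$ has identity component $\exp\tilde\fk$ and finitely generated component group $\pi_1X$.

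\begin{lem}\label{nochar}
If every $S_j$ has real rank at least two, then every continuous homomorphism $\vartheta:\tilde\Gamma\to\R$ is zero.
\end{lem}

\begin{proof}
Choose a continuous $\varphi:\tilde G\to\R$ with $\varphi(x\gamma)=\varphi(x)+\vartheta(\gamma)$. Then $k\mapsto\int_X(\varphi(kx)-\varphi(x))\,dx$ is a continuous character of the perfect group $\tilde G$, so it is zero. It agrees with $\vartheta$ on central elements of $\tilde G$ that lie in $\tilde\Gamma$. Hence $\vartheta$ descends to the lattice $\Gamma'$ in the universal cover $G'$ of $G$.

Let $R'$ be the radical of $G'$. The restriction of $\vartheta$ to $\Gamma'\cap R'$ extends uniquely to a character of the nilpotent group $R'$. This character is $\Gamma'$-invariant, hence $G'$-invariant by (L2), hence zero because $\fr=[\g,\fr]$. Repeating the averaging argument in $G'/R'$, we see that $\vartheta$ descends to a subgroup of finite index in $\prod\Gamma_j$. Now apply (L3).
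\end{proof}

\subsection{Partial hyperbolicity and regularity}

A constant is \emph{structural} if it depends only on $G$, $\Gamma$, $a_0$ and, when present, $b$. We write $K_0$ for large and $\theta$ for small positive structural constants. Constants $K$ may also depend on $f$ and $g$. The letter $\eps$ denotes a positive quantity that tends to zero as $f\to f_0$ in $C^1$ and $g\to L_b$ in $C^0$. All of these may change from line to line, finitely many times.

\emph{H\"older} always means H\"older with a structural exponent. We use the following elementary principle. If $\varphi_n$ is within $Ke^{-\theta n}$ of $\varphi$ and has H\"older constant at most $Ke^{K_0n}$, then $\varphi$ is H\"older.

For $f\in\mathrm{Diff}^\infty(X)$ close to $f_0$ in $C^1$ we have the following; see \cite{HPS}, \cite[Theorem B and its proof]{PSW97} and \cite[Theorem A]{PSW12}.
\begin{enumerate}[(P1)]
\item $Df$ has a dominated splitting close to $\bigoplus\g(s)$, with growth rates within $\eps$ of the numbers $s$. The bundles $E^s,E^c,E^u$ are H\"older. The leaves of $\W^s$ and $\W^u$ are uniformly $C^\infty$, and the local leaves depend continuously on $f$.
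\item $f$ is dynamically coherent. The leaves of $\W^{cs}$ and $\W^{cu}$ are uniformly $C^{10}$, and $E^s$, respectively $E^u$, is uniformly $C^9$ along them. Local stable and unstable holonomies between center leaves are $C^1$.
\item There is a bi-H\"older homeomorphism $h$, $\eps$-close to the identity, that maps the center leaves of $f$ onto the orbits of the identity component of $C$. It is $2$-bi-Lipschitz along these leaves, and
\[
h(fy)=\beta(y)h(y)
\]
for a H\"older map $\beta:X\to C$ that is $\eps$-close to $a_0$.
\end{enumerate}

\section{The center-fixing centralizer}\label{s:bundle}

\subsection{Unfolding the center leaves}

Let $B=C\times X$, and define $p,\pi:B\to X$ by $p(c,y)=y$ and $\pi(c,y)=c\,h(y)$. The group $C$ acts by left multiplication on the first factor. We lift $f$ by
\[
f(c,y)=(c\beta(y)^{-1},fy).
\]
This lift commutes with $C$ and preserves every fiber of $\pi$. By a \emph{fiber} we always mean a fiber of $\pi$. The first coordinate identifies a fiber with $C$, and $p$ maps each of its components onto a center leaf as a covering. Let $d^c$ be the lifted leaf distance. The maps $f^{\pm1}$ expand $d^c$ by at most $e^\eps$.

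Let $d$ be the product of the left-invariant metric on $C$ and the metric on $X$, truncated at $1$. Both $d$ and $d^c$ are $C$-invariant, and they are comparable for nearby points of a fiber. For $z=(c,y)$ and $v\in\g$ put $|v|_z=|\Ad(c^{-1})v|$. For $u\in U^\pm$ put $|u|_z=|\log u|_z$. By (P3), for $n\in\Z$,
\begin{gather}
e^{sn-\eps|n|}|v|_z\le|v|_{f^nz}\le e^{sn+\eps|n|}|v|_z\qquad(v\in\g(s)),\label{rates}\\
d(f^nz,f^nz')\le Ke^{K_0|n|}d(z,z')^\theta.\label{fhol}
\end{gather}

\begin{lem}\label{action}
There are continuous actions of $U^+$ and $U^-$ on $B$ with the following properties.
\begin{enumerate}[(a)]
\item We have $\pi(uz)=u\pi(z)$, $f(uz)=u(fz)$ and $c(uz)=(cuc^{-1})(cz)$. The map $u\mapsto p(uz)$ is a homeomorphism from $U^+$ onto $\W^u(pz)$, respectively from $U^-$ onto $\W^s(pz)$.
\item As $f\to f_0$, the actions converge uniformly on compact sets to $u(c,y)=(c,c^{-1}ucy)$.
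\item If $u(e,y)=(c,y')$, then $|c|\le K+\eps\log(1+|u|)$.
\item We have $d(uz,z)\le K|u|_z^\theta$ and $d(uz,uz')\le K(1+|u|_z)^{K_0}d(z,z')^\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
We treat $U^-$. A point near $x\in X$ is uniquely of the form $c^{-1}u^-u^+x$ with $c\in C$ and $u^\pm\in U^\pm$ near $e$. If $h(y')=c^{-1}u^-u^+h(y)$, then the corresponding factors for the pair $fy,fy'$ are $\beta(y)c\beta(y')^{-1}$ and $\beta(y)u^\pm\beta(y)^{-1}$.

Let $y'\in\W^s_{\rm loc}(y)$. The two forward orbits stay close, so $u^+=e$. The map $y'\mapsto u^-$ is continuous. It is injective because a local center leaf meets $\W^s_{\rm loc}(y)$ at most once. It is uniformly close to the corresponding map for $f_0$, so its image contains a ball about $e$ of structural size. For $u=u^-$ in this ball put $u(e,y)=(c,y')$, and extend by $C$-equivariance.

Thus, for small $|u|_z$, the point $uz$ is the only point near $z$ that lies over $u\pi(z)$ and projects into $\W^s_{\rm loc}(pz)$. This defines a local action commuting with $f$. By \eqref{rates}, the formula
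\begin{equation}\label{extend}
uz=f^{-n}(uf^nz),\qquad n\ge K_0+K_0\log(1+|u|_z),
\end{equation}
extends it to an action. Parts (a) and (b) follow.

Put $\beta_n(y)=\beta(f^{n-1}y)\cdots\beta(y)$. In (c), formula \eqref{extend} gives $c=\beta_n(y)^{-1}c'\beta_n(y')$ with $c'$ small. Conjugation by $a_0$ is an isometry of $C$, so $|a_0^{-n}\beta_n|\le\eps n$. This proves (c).

For small $u$, the points $y,y'$ lie in one local stable leaf for at least $\theta\log(1/|u|)$ backward iterates. So $d(y,y')\le K|u|^\theta$, and the first inequality in (d) follows because $h$ is H\"older.

For the second inequality put $N_u(c,y)=(c,h^{-1}(c^{-1}uc\,h(y)))$. For small $|u|_z$, the points $uz$ and $N_uz$ lie in one fiber at distance at most $K|u|_z^\theta$. Hence $f^{-n}N_uf^nz\to uz$ at a structural exponential rate. By \eqref{fhol} and the H\"older principle, $z\mapsto uz$ is uniformly H\"older where $|u|_z$ is small. The general case follows from \eqref{extend} and \eqref{fhol}.
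\end{proof}

A \emph{move with $\ell$ legs} is a formal product $\tau=cu_\ell\cdots u_1$ with $c\in C$ and $u_i\in U^+\cup U^-$. It acts on $B$. If $\bar\tau\in G$ is its value, then $\pi(\tau z)=\bar\tau\pi(z)$. By Lemma \ref{action}(a), products and inverses of moves act as moves, and legs add under composition. A \emph{compact family} of moves has a bounded number of legs, with all factors in a compact set.

\begin{lem}\label{access}
Let $B_1\subset B$ and $Q\subset G$ be compact. There is a compact family of moves, independent of $f$, with the following property. If $z,z'\in B_1$, $k\in Q$ and $k\pi(z)=\pi(z')$, then some $\tau$ in the family has $\tau z=z'$ and $\bar\tau=k$.
\end{lem}

\begin{proof}
By $C$-equivariance and composition, it suffices to treat $z,z'\in\{e\}\times X$ and $k$ near $e$. Since $U^\pm$ generate $G$, some product map $(U^+\times U^-)^\ell\to G$ is a submersion at a point over $e$. Let $w$ be a continuous section of it over a ball about $e$. By Lemma \ref{action}(b), the first coordinate $c(k')$ of $w(k')z$ is $\eps$-close to $e$. By Brouwer's theorem there is $k'$ with $k'=c(k')k$. The move $\tau=c(k')^{-1}w(k')$ has value $k$ and takes $z$ to the point of $\{e\}\times X$ over $k\pi(z)$, which is $z'$.
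\end{proof}

\subsection{Lifting the centralizer}

A \emph{symmetry} is a homeomorphism of $B$ of the form
\[
g(c,y)=(c\beta_g(y)^{-1},gy),\qquad g\in\cZ(f),
\]
that preserves every fiber and commutes with $f$ and with all moves. Symmetries form a group, and
\begin{equation}\label{coc}
h(gy)=\beta_g(y)h(y),\quad \beta_{gg'}=(\beta_g\circ g')\beta_{g'},\quad(\beta_g\circ f)\beta=(\beta\circ g)\beta_g.
\end{equation}

\begin{lem}\label{lift}
Let $b$ commute with $a_0$. If $f$ is $C^1$-close to $f_0$ and $g\in\cZ(f)$ is $C^0$-close to $L_b$, then $g$ lifts to a unique symmetry with $\beta_g$ $\eps$-close to $b$. In particular, the flow of any $Z\in\fz(f)$ lifts to a flow $g^Z_t$ of symmetries.
\end{lem}

\begin{proof}
Write $h(gy)=c(y)^{-1}u^-(y)u^+(y)\,b\,h(y)$ with small continuous factors, and put $\beta'=b\beta b^{-1}$. Computing $h(fgy)=h(gfy)$ in two ways gives
\[
u^\pm(fy)=\beta'(y)u^\pm(y)\beta'(y)^{-1},\qquad c(fy)^{-1}=\beta(gy)c(y)^{-1}\beta'(y)^{-1}.
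\]
The maps $u^\pm$ are bounded and $\beta'$ is close to $a_0$, so $u^\pm=e$. Take $\beta_g=c^{-1}b$. The lift preserves fibers and commutes with $C$ and $f$. Since $g$ preserves $\W^s$ and $\W^u$, the local description of $uz$ in Lemma \ref{action} shows that the lift commutes with $U^\pm$. For a flow, apply this with $b=e$ at small times.
\end{proof}

\section{Dynamics in the centralizer}\label{s:dyn}

\subsection{Limits of centralizers}

\begin{lem}\label{nosmall}
There is a structural $\eta>0$ such that, for $f$ close to $f_0$ and $0\ne Z\in\fz(f)$, we have $|\beta_{g^Z_t}(y)|>\eta$ for some $t$ and $y$.
\end{lem}

\begin{proof}
Suppose not, and fix $z_0\in B$. The points $g_tz_0$ stay in a compact set. Every point of a compact subset of $B$ is $\tau z_0$ with $\tau$ in a compact family, and $g_t\tau z_0=\tau g_tz_0$. So $g_{t_n}$ converges uniformly on compact sets as soon as $g_{t_n}z_0$ converges. The closure of the flow is therefore a non-trivial compact connected abelian group $\mathbb T$ of homeomorphisms commuting with all moves. It acts freely, because the moves act transitively.

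The moves with value $e$ act transitively on the fiber of $z_0$ and permute the $\mathbb T$-orbits. By (P2) they act on this fiber by $C^1$ diffeomorphisms. A compact subset of a manifold that is homogeneous under ambient $C^1$ diffeomorphisms is a submanifold \cite{RSS}. So $\mathbb T\cong\mathbb Tz_0$ is a torus, and it contains an involution.

If $\eta$ is less than the injectivity radius of $X$, the induced involution of $X$ is non-trivial. It moves every point by at most $\eta+2\eps$. For small $\eta$ this contradicts Newman's theorem \cite{New}, by which a non-trivial periodic homeomorphism of $X$ has an orbit of diameter at least a constant depending only on $X$.
\end{proof}

\begin{prop}\label{limit}
Let $f_n\to f_0$ in $C^1$, with $\dim\cZ(f_n)\ge l$. After passing to a subsequence, there is a closed subgroup $H$ of the centralizer of $a_0$ such that $\dim H\ge l$ and every $L_b$, $b\in H$, is a uniform limit of maps $g_n\in\cZ(f_n)$.
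\end{prop}

\begin{proof}
Fix $y_0\in X$. We first claim that if $g_n$ is a symmetry of $f_n$ and $\beta_{g_n}(y_0)\to b$, then $\beta_{g_n}\to b$ uniformly. Given points $y_n$, take moves $\tau_n$ in a compact family with $\tau_n(e,y_0)=(e,y_n)$. By Lemma \ref{action}(b), the $C$-factor of $\tau_n$ tends to $e$. So the first coordinate of $g_n(e,y_n)=\tau_ng_n(e,y_0)$ tends to $b^{-1}$. This proves the claim.

Pass to a subsequence along which the sets $\{\beta_g(y_0):g\text{ a symmetry of }f_n\}$ converge, in the sense of Kuratowski, to a closed set $H\subset C$. By the claim and \eqref{coc}, $H$ is a subgroup that commutes with $a_0$ and has the approximation property. Let $\fh$ be its Lie algebra, and suppose that $\dim\fh<l$.

Decrease $\eta$ so that the $\eta$-ball of $C$ lies in a logarithmic chart and contains no non-trivial subgroup. On an $l$-dimensional subspace of $\fz(f_n)$, with any norm, define
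\[
R_n(Z)=\max_{|t|\le1,\ y\in X}|\beta_{g^Z_t}(y)|.
\]
This function is continuous, even, and non-decreasing along rays. By Lemma \ref{nosmall} it exceeds $\eta$ on every ray, so $\{R_n\le\eta\}$ is compact. For small $\kappa_n>0$, the set $\{R_n(Z)+\kappa_n\|Z\|=\eta\}$ is thus a centrally symmetric $(l-1)$-sphere on which $\eta/2\le R_n\le\eta$. By the Borsuk--Ulam theorem it contains a point $Z_n$ such that
\begin{equation}\label{BU}
\log\beta_{g_1^{Z_n}}(y_0)-\log\beta_{g_{-1}^{Z_n}}(y_0)\perp\fh.
\end{equation}

If $t_n\to0$, then any limit $b$ of $\beta_{g^{Z_n}_{t_n}}$ has all its powers in the $\eta$-ball, so $b=e$. Together with the claim, this shows that a subsequence of the maps $(t,y)\mapsto\beta_{g_t^{Z_n}}(y)$ converges uniformly on $[-1,1]\times X$ to $\exp(t\xi)$, for some $\xi\in\fh$. We have $\xi\ne0$ because $R_n(Z_n)\ge\eta/2$. But \eqref{BU} gives $2\xi\perp\fh$, a contradiction.
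\end{proof}

\subsection{Finding a second hyperbolic direction}

Put $\fz_0=\ker(\Ad a_0-1)=\fz(f_0)$. Write $\xi_j$ for the image of $\xi\in\g$ in $\fs_j$. Since $\Ad(a_0)$ is semisimple, $\fz_0$ maps onto the centralizer $\fl_j$ of $a_0$ in $\fs_j$. Choose a Cartan decomposition $\fl_j=\fk_j\oplus\fp_j$ induced by one of $\fs_j$. Then $\dim\fp_j=m_j$, and $a_j$ is a non-zero central element of $\fl_j$ lying in $\fp_j$.

\begin{lem}\label{findb}
Every subalgebra $\fh\subset\fz_0$ with $\dim\fh>r(f_0)$ contains an element $\xi$ such that $(a_0,\exp\xi)$ has higher rank.
\end{lem}

\begin{proof}
The functional $t_j(\xi)=\tr(\ad\xi_j\ad a_j)/\tr((\ad a_j)^2)$ vanishes on $[\fh,\fh]$. So $\varrho_j(\xi)=\ad(\xi_j-t_j(\xi)a_j)$ is a representation of $\fh$ on $\fs_j$. The pair $(a_0,\exp\xi)$ has higher rank exactly when every $\varrho_j(\xi)$ has an eigenvalue off the imaginary axis.

The image of $\fh$ in $\fl_j$ has codimension at most $m_j-2$. It therefore contains an element of $\fp_j\setminus\R a_j$. So for each $j$ separately, some $\varrho_j(\xi)$ has a non-zero real eigenvalue.

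Let $\fh=\fh_1\ltimes\fh_2$ be a Levi decomposition, and let $\mathfrak a$ be a maximal split abelian subalgebra of $\fh_1$. On the solvable algebra $\mathfrak a+\fh_2$, the real parts of the eigenvalues of $\varrho_j$ are linear functionals. Suppose that they all vanish for some $j$. Then $\varrho_j(\fh_1)$ is compact, and $\fh_2$ acts by imaginary scalars on each irreducible complex subquotient. All of $\varrho_j(\fh)$ would then have imaginary spectrum, which is false. So every $\xi\in\mathfrak a+\fh_2$ outside finitely many proper subspaces works.
\end{proof}

\subsection{Proof of Theorem \ref{main}, assuming Theorem \ref{pair}}

(1) Otherwise there are counterexamples $f_n\to f_0$. Proposition \ref{limit} and Lemma \ref{findb} give a higher rank pair $(a_0,b)$ and maps $g_n\in\cZ(f_n)$ converging uniformly to $L_b$. For large $n$, Theorem \ref{pair} gives a contradiction.

(2) Choose $j$ with $m_j$ minimal, and write $a_0=k_0\exp a$. Then $\Ad(k_0)$ is an isometry. Let $M_j$ be a maximal compact subgroup of the centralizer of $a_0$ in $S_j$, with Lie algebra $\fk_j$. It contains the image of $k_0$.

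A cocompact lattice contains an $\R$-regular element, and the centralizer of that element has a compact orbit \cite[\S8]{Mos}. So $S_j/\Gamma_j$ contains a non-empty compact set that is invariant under $\exp(\R a_j)$ and lies in one orbit of the centralizer of $a_j$. Its $M_j$-saturation $F$ has the same properties, and in particular is a proper subset. Take a smooth $M_j$-invariant function $\varphi\ge0$ that vanishes on $F$ but not identically, and pull it back to $X$.

For small $\delta>0$ let $Y$ be the vector field $(1+\delta\varphi)a$. Let $f$ be its time-one map composed with $L_{k_0}$, which preserves $Y$. Then $f\to f_0$ in $C^\infty$ as $\delta\to0$. The algebra $\fz(f)$ contains $Y$ and every $\xi\in\fz_0$ with $\xi_j\in\fk_j$. Hence $\dim\cZ(f)\ge r(f_0)$.

Let $s_+$ be the largest $s$ with $\g(s)\ne0$. Computing modulo the invariant line $\R a$, we see that the top Lyapunov exponent of $f$ at a point is $s_+$ times the average of $1+\delta\varphi$ along its $Y$-orbit. It equals $s_+$ over $F$. It is larger at some other points, by the ergodic theorem for the invariant volume $(1+\delta\varphi)^{-1}dx$. An affine map has the same exponents at all points, so $f$ is not $C^1$ conjugate to one. Part (1) now gives $\dim\cZ(f)=r(f_0)$. \qed

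\section{Smoothness of the invariant foliations}\label{s:smooth}

From now on $f$ and $g$ are as in Theorem \ref{pair}. We lift $g$ by Lemma \ref{lift} and write $\alpha(n)=f^{n_1}g^{n_2}$ for $n\in\Z^2$. The goal of this section is the following.

\begin{prop}\label{smooth}
The maps $u\mapsto p(uz)$ are $C^\infty$ diffeomorphisms from $U^\pm$ onto the unstable and stable leaves. For $u$ and $z$ in compact sets, they and their inverses have bounded derivatives of every order. Moreover $E^s$ is uniformly $C^\infty$ along $\W^u$, and $E^u$ is uniformly $C^\infty$ along $\W^s$.
\end{prop}

By symmetry we consider only unstable leaves. The proof is completed in Section \ref{ss:pf}.

\subsection{Lyapunov spaces and polynomial sections}

\begin{lem}\label{lyap}
There is a decomposition $\g=\bigoplus\g_\chi(z)$, continuous in $z\in B$ and refining $\bigoplus\g(s)$, such that
\[
|v|_{\alpha(n)z}\le Ke^{\chi(n)+\eps|n|}|v|_z\qquad(v\in\g_\chi(z),\ n\in\Z^2).
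\]
The space $\g_\chi(e,y)$ is $\eps$-close to $\g_\chi$, and $\g_\chi(cz)=\Ad(c)\g_\chi(z)$. The decomposition is unchanged when $f$, $g$ or an element of $U^\pm$ is applied to $z$.
\end{lem}

\begin{proof}
On each $\g(s)$, the cocycle $\Ad\beta_g$ over $g$ is uniformly close to the constant $\Ad b$. By the cone criterion it has a continuous dominated splitting close to $\bigoplus\g_\chi$, with rates within $\eps$ of those of $\Ad b$. Extend this splitting to $B$ by $C$-equivariance. Inside $\g(s)$ it is characterized by the growth of $|v|_{g^nz}$ as $n\to\pm\infty$, with room for errors $e^{\eps|n|}$.

The norms at $g^nfz$ and $g^nz$ are uniformly comparable. By Lemma \ref{action}(c), the norms at $g^nuz=ug^nz$ and $g^nz$ differ by a factor at most
\[
K(1+|u|_{g^nz})^\eps=O(e^{\eps|n|}).
\]
This proves the invariance. The estimate then follows from \eqref{rates}.
\end{proof}

Let $\cE$ be either the trivial line bundle or $\mathrm{End}(TX)^*$. Diffeomorphisms act on its sections by push-forward.

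\begin{lem}\label{poly}
There is a normed H\"older vector bundle $\cP$ over $X$ whose fiber $\cP_y$ is a finite-dimensional space of $C^\infty$ sections of $\cE$ over $\W^u(y)$, with the following properties.
\begin{enumerate}[(a)]
\item The space $\cP_y$ depends only on the leaf, and $\alpha(n)_*\cP_y=\cP_{\alpha(n)y}$. Every $1$-jet at $y$ is attained. Unit vectors have uniformly bounded derivatives of every order on $\W^u_{\rm loc}(y)$.
\item The evaluation of unit vectors of $\cP_y$ at points of $\W^u_{\rm loc}(y)$ is jointly H\"older. The map $f_*^n$ has norm and H\"older constant at most $Ke^{K_0|n|}$.
\item For $0\ne\omega\in\Z^2$, each $\cP_y$ is spanned by vectors $\psi$ for which there is $\lambda_\psi\in\R$ with
\[
\|\alpha(n\omega)_*\psi\|=O\bigl(e^{(\lambda_\psi n+\eps|n|)|\omega|}\bigr)\qquad(n\in\Z).
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Jets.} By Lemma \ref{action}(d), local unstable leaves are H\"older in the base point in the $C^0$ topology. They are uniformly $C^\infty$, so by interpolation they are H\"older in every $C^i$ topology, with half the exponent. Hence the $k$-jets at $y$ of sections of $\cE|_{\W^u(y)}$ form a H\"older bundle $J$, on which $f$ and $g$ act by H\"older maps.

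The filtration of $J$ by order of vanishing has quotients $\mathrm{Sym}^i(E^u)^*\otimes\cE$. By (P1), the growth rates of $f_*$ on these quotients lie within $\eps$ of $-\Sigma$, where $\Sigma\subset\R$ is a discrete structural set independent of $k$. Exponential dichotomies pass to extensions. So, for $k$ structural, there is a continuous invariant splitting \cite{SS}
\[
J=\bigoplus_{s\in\Sigma}J(s),\qquad\|f_*^n|_{J(s)}\|\le Ke^{-sn+\eps|n|}.
\]
The summands are $g$-invariant, being defined by growth rates. They are H\"older, by the H\"older principle applied to the iterates of the graph transform.

Fix $D\notin\Sigma$ larger than all $s$ that occur in $1$-jets, and put $J'=\bigoplus_{s<D}J(s)$. Then $J'$ maps onto the $1$-jets.

\emph{Extension of jets.} Choose structural $\mu>0$ and $\Lambda$ such that $e^{-\mu}$ strictly bounds $Df^{-1}$ on $E^u$ and $e^\Lambda$ strictly bounds the action of $f$ on $\cE$. On bounded pieces of unstable leaves, all derivatives of $f^{-n}$ of positive order are $O(e^{-\mu n})$. All derivatives of the linear cocycle of $f^n$ on $\cE$, composed with $f^{-n}$, are $O(e^{\Lambda n})$. Let $\psi$ be a section near $f^{-n}y$ with zero $k$-jet at that point. Taylor's formula and the chain rule give, on a bounded piece of $\W^u(y)$,
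\begin{equation}\label{flat}
\|f^n_*\psi\|_{C^i}\le K_ie^{(\Lambda-(k+1)\mu)n}\|\psi\|_{C^{\max(i,k+1)}}.
\end{equation}
Fix $k\ge1$ with $(k+1)\mu-\Lambda>D+1$.

Define $\cP_y$ to be the space of smooth sections $\psi$ over $\W^u(y)$ such that the $C^{k+1}$ norm of $f_*^{-n}\psi$ on the unit ball about $f^{-n}y$ is $O(e^{Dn})$ as $n\to+\infty$. The radius of the ball is immaterial. So $\cP_y$ depends only on the leaf and is equivariant under $f$ and $g$. The jet map sends $\cP_y$ into $J'_y$, and it is injective by \eqref{flat}.

Conversely, let $\iota(j)$ be the Taylor polynomial of a jet $j$ in a local chart. For $j\in J'_y$ put
\[
\psi_j=\lim_{n\to\infty}f^n_*\iota(f_*^{-n}j).
\]
By \eqref{flat}, the limit does not depend on the charts, and the error at step $n$ is $O(e^{-n}\|j\|)$ in every $C^i$ norm. We have $f_*\psi_j=\psi_{f_*j}$, so $\psi_j\in\cP_y$. Thus $\cP\cong J'$, which proves (a). The $n$-th approximation has H\"older constant at most $Ke^{K_0n}$ in $j$ and in the point of evaluation. This gives (b).

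\emph{Exponents.} Let $I$ denote H\"older local identifications of nearby fibers of $J(s)$. For $y'\in\W^s(y)$, the limit
\[
\mathrm{Hol}_{y,y'}=\lim_{n\to\infty}f_*^{-n}\circ I_{f^ny,f^ny'}\circ f_*^n
\]
exists on $J(s)$, because the H\"older errors $e^{-\theta n}$ beat the distortion $e^{2\eps n}$. For the same reason it commutes with $f_*$ and $g_*$. It is uniformly bounded for $y'\in\W^s_{\rm loc}(y)$.

Write $y=pz$ and $y'=p(uz)$. Since $|u|_{\alpha(n\omega)z}=O(e^{K_0|n\omega|})$, at most $K_0|n\omega|+O(1)$ iterates of $f$ bring $\alpha(n\omega)y$ and $\alpha(n\omega)y'$ into one local stable leaf. The holonomy between these two points therefore has norm $O(e^{\eps|n\omega|})$. Hence property (c) passes from $y$ to $y'$, with a structural multiple of $\eps$. The same holds along unstable leaves.

By Oseledets' theorem, (c) holds at some point. By Lemma \ref{access}, every other point is reached from it in a structural number of legs.
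\end{proof}

Let $\sigma=1$ if $\cE$ is trivial. Otherwise let $\sigma$ be the projection onto $E^s$ along $E^c\oplus E^u$. In both cases $\sigma$ is a H\"older section of $\cE^*$ invariant under $f$ and $g$. For $z\in B$, $\psi\in\cP_{pz}$ and $u\in U^+$ put
\[
\Phi(z,\psi,u)=\langle\psi,\sigma\rangle(p(uz)).
\]
By Lemmas \ref{action}(a) and \ref{poly}(a),
\begin{equation}\label{equiv}
\begin{gathered}
\Phi(\alpha(n)z,\alpha(n)_*\psi,u)=\Phi(z,\psi,u)=\Phi(cz,\psi,cuc^{-1}),\\
\Phi(u'z,\psi,u)=\Phi(z,\psi,uu')\qquad(u'\in U^+).
\end{gathered}
\end{equation}
For $z'$ near $z$, let $\psi'\in\cP_{pz'}$ correspond to $\psi$ in a local trivialization. Then
\begin{align}
|\Phi(z,\psi,u)|&\le K(1+|u|_z)^{K_0}\|\psi\|,\label{size}\\
|\Phi(z,\psi,u)-\Phi(z',\psi',u)|&\le K(1+|u|_z)^{K_0}\|\psi\|\,d(z,z')^\theta.\label{diff}
\end{align}
For small $|u|_z$ these follow from Lemmas \ref{action}(d) and \ref{poly}(b). In general, first apply $f^{-n}$ with $n$ about $K_0+K_0\log(1+|u|_z)$.

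Fix $\chi$ with $0\ne\g_\chi\subset\fu^+$. Let $\Theta(z)$ be the finite-dimensional space of functions
\[
\g_\chi(z)\ni v\mapsto\Phi(z,\psi,\exp v),\qquad\psi\in\cP_{pz}.
\]
An equality $\Theta(z)=\Theta(z')$ includes equality of the domains. We have $\Theta(fz)=\Theta(z)$ and $\Theta(cz)=\Theta(z)\circ\Ad(c)^{-1}$.

\begin{prop}\label{theta}
We have $\Theta(uz)=\Theta(z)$ for all $z\in B$ and $u\in U^+\cup U^-$.
\end{prop}

The next two subsections prove this. We do not yet know that $\dim\Theta$ is constant, so $\Theta$ could be discontinuous. For this reason we work with a scale of equivalence relations. Write $z\sim_\ell z'$ if $\Theta(\tau z)=\Theta(\tau z')$ for every move $\tau$ with at most $\ell$ legs. These relations are invariant under $C$ and $f$. Applying a move with $\ell'$ legs to both points lowers the index by at most $\ell'$.

\subsection{Invariance along directions contracted by a wall}

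\begin{lem}\label{wall}
Fix $\ell$, and let $\eps$ be small enough. Suppose that $\chi'\notin\R\chi$ and that $\g_{\chi'}$ lies in $\fu^+$ or $\fu^-$. Then $\exp(v)z\sim_\ell z$ for all $z\in B$ and $v\in\g_{\chi'}(z)$.
\end{lem}

\begin{proof}
Choose $0\ne\omega\in\Z^2$ with $|\chi(\omega)|\le\eps|\omega|$. Call $z,z'$ \emph{$\lambda$-asymptotic} if, possibly after replacing $\omega$ by $-\omega$,
\[
d(\alpha(n\omega)z,\alpha(n\omega)z')=O(e^{-\lambda n|\omega|})\qquad(n\to+\infty).
\]
We only compare points in one orbit of the group generated by $U^\pm$. Such points have the same Lyapunov spaces.

We claim that, for fixed $\lambda>0$ and small $\eps$, $\lambda$-asymptotic points $z,z'$ have the same $\Theta$. For $u\in\exp\g_\chi(z)$, Lemma \ref{lyap} gives $|u|_{\alpha(n\omega)z}=O(e^{\eps|n\omega|})$ in both time directions. Let $\psi$ be one of the spanning vectors in Lemma \ref{poly}(c), and let $\theta$ be the exponent in \eqref{diff}.

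If $\lambda_\psi>\theta\lambda/2$, apply \eqref{size} at $\alpha(-n\omega)z$ and let $n\to\infty$. By \eqref{equiv}, $\Phi(z,\psi,u)=0$ for all such $u$.

If $\lambda_\psi\le\theta\lambda/2$, apply \eqref{diff} at $\alpha(n\omega)z$ and $\alpha(n\omega)z'$, and pull back by \eqref{equiv}. This gives $\psi_n\in\cP_{pz'}$ with $\Phi(z',\psi_n,u)\to\Phi(z,\psi,u)$ for all such $u$.

A finite-dimensional space of functions is closed under pointwise limits. So $\Theta(z)\subset\Theta(z')$, and the claim follows by symmetry.

Every element of $U^\pm$ is a product of at most $\dim\g$ elements $\exp w$, each with $w$ in a single space $\g_{\chi''}(z)\subset\fu^\pm$. There are two kinds of such factors.
\begin{itemize}
\item If $\chi''\notin\R\chi$, then $|\chi''(\omega)|\ge\theta|\omega|$. By Lemmas \ref{lyap} and \ref{action}(d), $\exp w$ takes every point of the orbit to a $\lambda_0$-asymptotic point, with $\lambda_0>0$ structural.
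\item If $\chi''\in\R\chi$, then $|w|_{\alpha(n\omega)z}=O(e^{\eps|n\omega|})$. By Lemma \ref{action}(d), $\exp w$ takes $\lambda$-asymptotic pairs to $(\theta\lambda-\eps)$-asymptotic pairs.
\end{itemize}
Let $\tau$ be a product of at most $\ell\dim\g$ such factors. We show by induction that $\tau z$ and $\tau\exp(v)z$ are joined by a finite chain of $\lambda$-asymptotic pairs, with $\lambda>0$ depending only on $\ell$ and structural data. The initial pair is $\lambda_0$-asymptotic. A factor of the first kind adds one pair at each end of the chain. A factor of the second kind is applied to the whole chain.

By the claim, $\Theta(\tau z)=\Theta(\tau\exp(v)z)$. A final factor in $C$ preserves this equality.
\end{proof}

\subsection{Propagating the invariance}

Each of the next three lemmas lowers the index by at most a structural number $\ell_0$. The smallness of $\eps$ that they require does not depend on $\ell$. Within their proofs we omit the index.

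\begin{lem}\label{closed}
If $z_n\sim_\ell z_n'$, $z_n\to z$ and $z_n'\to z'$, then $z\sim_{\ell-\ell_0}z'$.
\end{lem}

\begin{proof}
Using $C$, assume that $z\in\{e\}\times X$. By Lemma \ref{access} there are moves $\tau_n$, in a structural compact family, with $\tau_nz_n=z$. Along a subsequence $\tau_n\to\tau_\infty$, and $\tau_\infty z=z$. Put $z_n''=\tau_\infty^{-1}\tau_nz_n'$. Then $z_n''\sim z$ and $z_n''\to z'$.

For a move $\tau$ with at most $\ell-\ell_0$ legs, $\Theta(\tau z_n'')=\Theta(\tau z)$ for all $n$. By continuity, $\g_\chi(\tau z')=\g_\chi(\tau z)$. By \eqref{diff}, every element of $\Theta(\tau z')$ is a pointwise limit of elements of $\Theta(\tau z)$. So $\Theta(\tau z')\subset\Theta(\tau z)$. The reverse inclusion follows by symmetry.
\end{proof}

Call an ideal $\fn\subset\g$ \emph{$\ell$-inert} if $uz\sim_\ell z$ for all $z\in B$ and all $u\in\exp(\fn\cap\fu^\pm)$. Ideals are graded by the spaces $\g(s)$, so a sum of $\ell$-inert ideals is $\ell$-inert.

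\begin{lem}\label{spread}
Let $v$ lie in $\fu^+$ or $\fu^-$. Suppose that, for one point $z_0$, we have $\exp(tv)z_0\sim_\ell z_0$ for all $t$. Then the ideal $\fn$ generated by $v$ is $(\ell-\ell_0)$-inert.
\end{lem}

\begin{proof}
Using $C$, assume that $z_0\in\{e\}\times X$. Write $\pi z_0=x_0\Gamma$, with $x_0$ in a fixed compact subset of $G$. By (L2), there are finitely many $\gamma_i\in\Gamma$, independent of $v$, such that the vectors $v_i=\Ad(\gamma_ix_0^{-1})v$ span $\fn$.

Let $z$ lie near $\{e\}\times X$, and write $\pi z=x\Gamma$ with $x$ in a fixed compact set. Lemma \ref{access} gives a move $\tau$, in a structural compact family, with $\tau z_0=z$ and $\bar\tau=x\gamma_ix_0^{-1}$. The point $z'=\tau\exp(tv)z_0$ satisfies
\[
z'\sim z,\qquad\pi z'=x\exp(tv_i)\Gamma,\qquad d(z,z')\le K|t|^\theta.
\]
Do this successively for all $i$. The map $(t_i)\mapsto\prod\exp(t_iv_i)$ is a submersion at $0$ into the Lie subgroup with Lie algebra $\fn$. Using $C$-equivariance, we conclude the following. For every $z\in B$ and every $w\in\fn$ with $|w|_z$ small, there is $z'\sim z$ with
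\[
\pi z'=\exp(w)\pi z,\qquad d(z,z')\le K|w|_z^\theta.
\]

Now let $z\in B$ and $w\in\fn\cap\fu^-$ be arbitrary. Apply this conclusion at $f^nz$, where $|w|_{f^nz}=O(e^{-\theta n})$. We get $z_n'\sim f^nz$ in the fiber of $\exp(w)f^nz$. By Lemma \ref{action}(d), the two points of this fiber are at distance $O(e^{-\theta n})$. Since $f^{-n}$ expands $d^c$ by at most $e^{\eps n}$, the points $f^{-n}z_n'\sim z$ converge to $\exp(w)z$. Lemma \ref{closed} gives $\exp(w)z\sim z$. For $\fu^+$, reverse time.
\end{proof}

The next lemma is needed only when some $S_j$ is not simple.

\begin{lem}\label{irred}
Let $\fn$ be an $\ell$-inert ideal whose image in some $\fs_j$ is neither $0$ nor $\fs_j$. Then there are $z_0\in B$ and $v\in\fu^+\setminus\fn$ such that $\exp(tv)z_0\sim_{\ell-\ell_0}z_0$ for all $t$.
\end{lem}

\begin{proof}
Choose simple ideals $\fs'$ and $\fs''$ of $\fs_j$, the first inside the image of $\fn$ and the second outside it. Denote the projections of $\xi\in\g$ to them by $\xi'$ and $\xi''$. Put $\fn^+=\fn\cap\fu^+$, and fix $w\in\fn^+$ with $w'\ne0$.

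\emph{Step 1: a close return.} Fix $z\in\{e\}\times X$ and a large integer $T$. The points $\exp(iw)z$, $0\le i\le T$, are all equivalent. By Lemma \ref{action}(c) they lie in $\{|c|\le K+\eps\log T\}\times X$, a set covered by $KT^\eps$ translates of a fixed compact set. So two of them are within $T^{-\theta}$ of each other. Translating by $C$, we obtain $z_1\in\{e\}\times X$ and $z_2=uz_1\sim z_1$, where $u\in\exp\fn^+$ and
\[
d(z_1,z_2)\le T^{-\theta},\qquad|u|\le KT^2,\qquad|(\log u)'|\ge T^{-\eps}/K.
\]
Write $\pi z_2=\exp(\xi)\pi z_1$ with $|\xi|\le KT^{-\theta}$. Then $\exp(-\xi)u$ is conjugate, by a bounded element, to some $\gamma\in\Gamma$. For large $T$ this $\gamma$ acts non-trivially on $\fs'$. On $\fs''$ it acts as a bounded conjugate of $\exp(-\xi)$. Lemma \ref{liouville} gives $|\xi''|\ge T^{-K_0}$ for large $T$.

\emph{Step 2: an unstable displacement.} The algebra $\fs''$ is simple, and the image of $\fu^+$ in it is non-zero. So there is a fixed finite subset of $G$ containing, for every $\xi''$, an element $k$ such that $\Ad(k)\xi''$ has unstable component at least $\theta|\xi''|$. Apply a fixed move with value $k$ to both points. We may then assume that $\xi''$ itself has this property. The point $z_1$ stays in a fixed compact set, and the bounds on $d(z_1,z_2)$, $\xi$ and $\xi''$ persist with new constants.

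Write $\exp\xi=u^+u^-c$, with factors of size at most $KT^{-\theta}$. Then $\log u^+$ is at distance at least $T^{-K_0}$ from $\fn^+$. By Lemma \ref{action}(d),
\[
z_2=u^+u^-cz_3,\qquad\pi z_3=\pi z_1,\qquad d^c(z_1,z_3)\le KT^{-\theta}.
\]

\emph{Step 3: expansion.} Fix $\delta\in(0,1)$. Let $n$ be the first time at which the distance from $\log u^+$ to $\fn^+$, in the norm $|\cdot|_{f^nz_1}$, exceeds $\delta$. By \eqref{rates}, this distance is at most $K_0\delta$, and $n\le K_0\log T$. The quantities
\[
|u^-|_{f^nz_1},\qquad|\log c|_{f^nz_1},\qquad d^c(f^nz_1,f^nz_3)
\]
are at most $Ke^{\eps n}T^{-\theta}$, so they tend to zero as $T\to\infty$.

We have $f^nz_1\sim u^+u^-cf^nz_3$. Translate by $C$ so that $f^nz_1$ lands in $\{e\}\times X$. Since $\fn$ is inert, we may delete from the left of $u^+$ any factor in $\exp\fn^+$. Now let $T\to\infty$ along a subsequence. Lemma \ref{closed} yields $z_\delta\in\{e\}\times X$ and $v_\delta\in\fu^+$ with
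\[
v_\delta\perp\fn^+,\qquad\delta\le|v_\delta|\le K_0\delta,\qquad\exp(v_\delta)z_\delta\sim z_\delta.
\]
Each $\exp(iv_\delta)$, $i\in\Z$, is a move with one leg. By transitivity, $\exp(iv_\delta)z_\delta\sim z_\delta$ for all $i$, at a total cost of one leg. Let $\delta\to0$ along a sequence for which $z_\delta\to z_0$ and $v_\delta/|v_\delta|\to v$, and apply Lemma \ref{closed} once more.
\end{proof}

\begin{proof}[Proof of Proposition \ref{theta}]
Take $\ell=(2\dim\g+1)\ell_0$. The spaces $\fu^\pm$ generate $\g$, and $(a_0,b)$ has higher rank. So for each $j$ there is $\chi'\notin\R\chi$ such that $\g_{\chi'}$ lies in $\fu^\pm$ and has non-zero image in $\fs_j$. The nearby space $\g_{\chi'}(e,y)$ also has non-zero image.

Lemmas \ref{wall} and \ref{spread} give an $(\ell-\ell_0)$-inert ideal with non-zero image in every $\fs_j$. If one of these images is proper, Lemmas \ref{irred} and \ref{spread} enlarge the ideal at a cost of $2\ell_0$. After at most $\dim\g$ steps we reach a $0$-inert ideal that maps onto $\g/\fr$. This ideal is $\g$.
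\end{proof}

\subsection{Proof of Proposition \ref{smooth}}\label{ss:pf}

Fix $z_0\in\{e\}\times X$, and let $\mathcal O$ be its orbit under the group generated by $U^\pm$. Choose a basis $(v_i)$ of $\fu^+$ adapted to the spaces $\g_\chi(z_0)$. By Proposition \ref{theta}, the functions $t\mapsto\Phi(z,\psi,\exp tv_i)$, $\psi\in\cP_{pz}$, form a finite-dimensional space that is the same for all $z\in\mathcal O$. By \eqref{equiv} this space is translation invariant, so it consists of exponential polynomials. On it, each derivative at $0$ is bounded by a constant times the supremum over $[-1,1]$.

Regard the $v_i$ as right-invariant vector fields on $U^+$. We have shown that $v_i^k\Phi(z,\psi,\cdot)$ exists and is locally bounded, for all $i$ and $k$. The operators $\sum_iv_i^{2k}$ are elliptic, so $\Phi(z,\psi,\cdot)$ is $C^\infty$. The bounds are uniform for $\|\psi\|\le1$ and for $z$ in a bounded part of $\mathcal O$. By Lemma \ref{access} and $C$-equivariance, they are uniform for $z$ in any compact subset of $B$.

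For trivial $\cE$, the space $\cP_y$ contains coordinates on a piece of $\W^u(y)$ of uniform size. So $u\mapsto p(uz)$ is uniformly $C^\infty$. For $\cE=\mathrm{End}(TX)^*$, the space $\cP_y$ contains a local frame. So $u\mapsto E^s(p(uz))$ is uniformly $C^\infty$ too.

It remains to show that $u\mapsto p(uz)$ has no critical point. Let $j(y)\ge0$ be the Jacobian of $u\mapsto p(u(e,y))$ at $u=e$. By interpolation with Lemma \ref{action}(d), $j$ is H\"older. Equivariance gives
\[
j(fy)\,\bigl|\det\Ad\beta(y)|_{\fu^+}\bigr|=\bigl|\det Df|_{E^u(y)}\bigr|\,j(y),
\]
so $e^{-\eps}j\le j\circ f\le e^\eps j$. If $j(y)=0$ and $y'\in\W^s(y)$, then
\[
j(y')\le e^{\eps n}j(f^ny')=O(e^{\eps n-\theta n}),
\]
so $j(y')=0$. The same holds along $\W^u$. By Lemma \ref{access}, $j$ vanishes everywhere or nowhere. The first case contradicts Sard's theorem, because $u\mapsto p(uz)$ maps onto the leaf. Hence $j$ is bounded below, and the proposition follows. \qed

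\section{Rigidity}\label{s:rigid}

\subsection{A Lie algebra of vector fields}

We use Journ\'e's theorem \cite{Jou} in the following form. A map that is uniformly $C^9$ along two complementary continuous foliations with uniformly $C^9$ leaves is $C^8$. By (P2) and Proposition \ref{smooth}, $E^s$ and $E^u$ are therefore $C^8$.

Let $q^\pm$ be smooth local submersions on $X$ whose level sets are plaques of the orbits of $CU^\mp$. The level sets of $q=(q^+,q^-)$ are plaques of $C$-orbits. The map $q^+\circ h$ is constant along local center-stable leaves. It sends $p(u(e,y))$ to $q^+(uh(y))$ for small $u\in U^+$, so it is a uniformly smooth local diffeomorphism along unstable leaves. The symmetric statements hold for $q^-\circ h$. By Journ\'e's theorem, $q\circ h$ is a $C^8$ submersion.

Near $\{e\}\times X$, the map $(\pi,p)$ identifies $B$ locally with the submanifold $\{(x,y):q(x)=q(h(y))\}$ of $X\times X$. Translating by $C$ makes $B$ a $C^8$ manifold. The maps $\pi$ and $p$ are submersions, and $C$ and $f$ act by diffeomorphisms.

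For $v$ in $\fu^+$, $\fu^-$ or $\fc$, let $\hat v$ be the generator of the action of $\exp(tv)$ on $B$. It is the unique vector field that $D\pi$ sends to the right-invariant field $v$ and $Dp$ sends into $E^u$, $E^s$ or $0$, respectively. Hence it is $C^7$. Extend $v\mapsto\hat v$ linearly. We use the sign convention for brackets that makes the generators of a left action a homomorphism.

\begin{lem}\label{central}
The fields $\hat v$, $v\in\fu^\pm$, generate a finite-dimensional Lie algebra $\hat\g$, which is a perfect central extension of $\g$.
\end{lem}

\begin{proof}
For $v_i\in\g(s_i)$, consider
\[
\Omega(v_1,v_2)=[\hat v_1,\hat v_2]-\widehat{[v_1,v_2]},\qquad\Omega'(v_1,v_2,v_3)=[\Omega(v_1,v_2),\hat v_3].
\]
These continuous fields are tangent to the fibers, $f$-invariant, multilinear and $C$-equivariant. Since $\{e\}\times X$ is compact, the length of $\Omega(v_1,v_2)$ at $z$, measured along the fiber, is at most $K|v_1|_z|v_2|_z$. Apply this at $f^nz$ and use \eqref{rates}. The length at $z$ is then $O(e^{(s_1+s_2)n+\eps|n|})$ for all $n\in\Z$. So $\Omega(v_1,v_2)=0$ if $s_1+s_2\ne0$. In the same way $\Omega'(v_1,v_2,v_3)=0$ if $s_1+s_2+s_3\ne0$. Thus every $\Omega(v_1,v_2)$ commutes with $\hat\fu^\pm$. Also $\Omega(v_1,\cdot)=0$ for $v_1\in\fc$, by equivariance.

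Let $\hat\g_0$ be the span of the fields $[\hat v,\hat w]$ with $v\in\g(s)$, $w\in\g(-s)$ and $s>0$. Each $Y\in\hat\g_0$ projects under $\pi$ to some $\bar Y\in\fc$. By the previous paragraph,
\[
[Y,\hat v]=\widehat{[\bar Y,v]}\qquad(v\in\fu^\pm).
\]
With the Jacobi identity, this shows that $\hat\g=\hat\fu^-\oplus\hat\g_0\oplus\hat\fu^+$ is closed under brackets. It maps onto $\g$. The kernel consists of the $Y$ with $\bar Y=0$, and these are central. Taking $Y$ with $\bar Y=a$ shows that $[\hat\g,\hat\g]$ contains $\hat\fu^\pm$. So $\hat\g$ is perfect.
\end{proof}

A finite-dimensional Lie algebra of vector fields generated by complete fields integrates to an action of its simply connected group \cite{Pal}. The proof needs only the finite regularity we have. Since $\hat\g$ is a quotient of $\tilde\g$, we obtain a $C^1$ action of $\tilde G$ on $B$ that extends the actions of $U^\pm$. It covers the action on $X$ and commutes with $f$ and $g$.

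For $\tilde c\in\tilde C$ with image $c\in C$, put
\[
\nu(\tilde c)=\tilde c^{-1}\circ c,
\]
where $\tilde c$ acts as an element of $\tilde G$ and $c$ acts on the first coordinate of $B$. This map preserves fibers. It commutes with $U^\pm$, and hence with $\tilde G$. It follows that $\nu$ is an action of $\tilde C$.

Let $W=\pi^{-1}(e\Gamma)$, identified with $C$, and let $z_0\in W$ correspond to $e$. The group $\tilde\Gamma$ acts on $W$ and commutes with $\nu$. Every compact subset of $\tilde G$ is covered by a compact family of words in $U^\pm$. So Lemma \ref{action}(b) describes the limit of these actions on $W$ as $f\to f_0$. Uniformly on compact sets, the action of $\tilde\Gamma$ tends to the trivial action, and $\nu(\tilde c)$ tends to left translation by $c$.

\subsection{Triviality of the monodromy}

Fix a complement $\fm$ of $\tilde\fk$ in the Lie algebra of $\tilde C$.

\begin{lem}\label{mono}
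Let $f$ be close enough to $f_0$. Then $\xi\mapsto\nu(\exp\xi)z_0$ is a $C^1$ diffeomorphism from a fixed ball in $\fm$ onto a neighborhood of $z_0$ in $W$ of uniform size. Moreover $\tilde\Gamma$ fixes $z_0$.
\end{lem}

\begin{proof}
It suffices to prove this for large $n$ along any sequence $f_n\to f_0$ of maps to which the construction above applies. Let $\Lambda_n\subset\tilde C$ be the stabilizer of $z_0$ under $\nu$, with Lie algebra $\fl_n$. Then $\dim\fl_n\ge\dim\tilde\fk$, and every limit of elements of the $\Lambda_n$ has trivial image in $G$. Hence $\fl_n\to\tilde\fk$, and $\fl_n$ is complementary to $\fm$ for large $n$.

In a fixed neighborhood of $e$, every element is uniquely a product of small elements of $\exp\fm$ and $\exp\fl_n$. A small non-trivial element of $\Lambda_n\cap\exp\fm$ would have a power in $\exp\fm$ of a fixed size, which is impossible for large $n$. So $\Lambda_n$ agrees with $\exp\fl_n$ in this neighborhood. The map in the statement is therefore an injective local diffeomorphism. It converges uniformly to a chart of $C$, so its image has uniform size.

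For each $\gamma\in\tilde\Gamma$ and large $n$, we can thus write $\gamma z_0=\nu(\exp\xi_n(\gamma))z_0$, with $\xi_n(\gamma)\in\fm$ tending to $0$. Since $\tilde\Gamma$ commutes with $\nu$,
\[
\exp\xi_n(\gamma')\exp\xi_n(\gamma)\in\exp\xi_n(\gamma\gamma')\,\Lambda_n.
\]
Hence, with a constant independent of $n$,
\begin{equation}\label{thur}
\xi_n(\gamma\gamma')=\xi_n(\gamma)+\xi_n(\gamma')+O(|\xi_n(\gamma)|\,|\xi_n(\gamma')|).
\end{equation}
For $\kappa\in\tilde\fk$, the element $\exp\kappa$ acts as $\nu(\exp(-\kappa))$. As $\kappa$ is central, $\xi_n(\exp\kappa)$ is the projection of $-\kappa$ to $\fm$ along $\fl_n$. In particular it is linear in $\kappa$.

Take a finite set consisting of lifts of generators of $\pi_1X$ and the exponentials of a basis of $\tilde\fk$. Let $\delta_n$ be the maximum of $|\xi_n|$ on this set. If $\delta_n=0$, then $\tilde\Gamma$ fixes $z_0$. Suppose that $\delta_n>0$ infinitely often. By \eqref{thur}, a subsequence of $\xi_n/\delta_n$ converges pointwise to a non-zero homomorphism $\tilde\Gamma\to\fm$. It is linear on $\exp\tilde\fk$, hence continuous. Since $(a_0,b)$ has higher rank, every $S_j$ has real rank at least two. This contradicts Lemma \ref{nochar}.
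\end{proof}

\subsection{Proof of Theorem \ref{pair}}

By Lemma \ref{mono}, the formula
\[
h_1(k\tilde\Gamma)=p(kz_0)\qquad(k\in\tilde G)
\]
defines a $C^1$ map of $X=\tilde G/\tilde\Gamma$ to itself. It is $C^0$-close to the identity. For $x=k\tilde\Gamma$, $u\in U^\pm$, and $\tilde c\in\tilde C$ with image $c$, we have
\begin{equation}\label{h1}
h_1(ux)=p(ukz_0),\qquad h_1(cx)=p(k\,\nu(\tilde c)^{-1}z_0).
\end{equation}
By Proposition \ref{smooth} and Lemma \ref{mono}, $Dh_1$ maps $\fu^+$, $\fu^-$ and $\fc$ onto $E^u$, $E^s$ and $E^c$. So $h_1$ is a covering. It is homotopic to the identity, and hence is a $C^1$ diffeomorphism.

Let $\tilde a_0$ be a lift of $a_0$. The point $\nu(\tilde a_0)fz_0\in W$ is close to $z_0$. By Lemma \ref{mono}, $fz_0=\nu(\tilde a_1)^{-1}z_0$ for some $\tilde a_1\in\tilde C$ close to $\tilde a_0$. Its image $a_1$ lies in $a_0\exp\fc$. Since $f$ commutes with $\tilde G$, \eqref{h1} gives
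\[
f(h_1x)=p(kfz_0)=p(k\,\nu(\tilde a_1)^{-1}z_0)=h_1(a_1x).
\]
The same argument applies to $g$ and $b$.

Finally, by \eqref{h1} and Proposition \ref{smooth}, $h_1$ has continuous derivatives of all orders along the orbits of $U^+$ and of $U^-$. The two homogeneous distributions $\fu^\pm$ generate $TX$ under brackets. By \cite[Theorem 2.1]{KS94}, a function with continuous derivatives of all orders along each of two such distributions is $C^\infty$. So $h_1$ is a $C^\infty$ diffeomorphism. This proves Theorem \ref{pair}, and with it Theorem \ref{main} and Corollary \ref{conj3}. \qed

\end{document}
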